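\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Hy}{\mathbf H^3}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\id}{\operatorname{id}}

\title{Global rigidity of Anosov actions of lattices in $\SL(2,\C)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study actions on tori of a lattice in $\SL(2,\C)$ whose linear part is a
holomorphic representation of $\SL(2,\C)$, irreducible if the lattice has
cusps. We prove that a smooth action of this kind with an Anosov element is
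smoothly conjugate to an affine action. An invariant measure of full support is
assumed only when the linear part contains the standard representation. In
particular, global rigidity holds for Bianchi groups, although they have rank
one and lack property~(T).
\end{abstract}

Let $\Gamma$ be a lattice in $G=\SL(2,\C)$, and let
$\rho\colon G\to\operatorname{GL}(V)$ be a finite dimensional holomorphic
representation without nonzero invariant vectors. Thus $V$ is a direct sum of
symmetric powers $P_k=\operatorname{Sym}^k\C^2$ with $k\geq1$. Suppose that
$\rho(\Gamma)$ preserves a lattice $\Lambda\subset V$, and consider the torus
\[
T=V/\Lambda .
\]
The main examples are the Bianchi groups $\SL(2,\mathcal O)$, where
$\mathcal O$ is the ring of integers of an imaginary quadratic field. They
preserve a lattice in each $P_k$; for instance, $\SL(2,\Z[i])$ acts on the
$4$-torus $\C^2/\Z[i]^2$. Cocompact examples come from quaternion algebras over
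the same fields.

An action $\alpha$ of $\Gamma$ on $T$ by homeomorphisms has \emph{linear part}
$\rho$ if each $\alpha(\gamma)$ induces $\rho(\gamma)$ on $\pi_1(T)=\Lambda$.
It is \emph{affine} if all the $\alpha(\gamma)$ are affine maps. A
differentiable action is \emph{Anosov} if at least one $\alpha(\gamma)$ is an
Anosov diffeomorphism.

The \emph{global rigidity problem} asks whether an action with a given linear
part is semiconjugate to an affine action and, in the Anosov case, whether it
is smoothly conjugate to one. It goes back to Hurder \cite{Hurder} and
Katok--Lewis \cite{KL}; see \cite[\S1.1]{BRHW}. The answer is negative for
$\SL(2,\Z)$ acting on the $2$-torus \cite{Hurder}, and as far as we know all
positive answers for lattices have been in higher rank. We solve the problem
for lattices in $\SL(2,\C)$ under the following hypotheses.

\begin{theorem}
\label{thm:top}
Let $\alpha$ be an action of $\Gamma$ on $T$ by homeomorphisms, with linear
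part $\rho$. Assume that
\begin{enumerate}
\item[(a)] if $\Gamma$ is not cocompact, then $V$ is irreducible;
\item[(b)] if $V$ contains $P_1$ or $P_2$, then $\alpha$ preserves a
probability measure of full support.
\end{enumerate}
Then there are an affine action $\alpha_0$ with linear part $\rho$ and a
continuous map $h\colon T\to T$, homotopic to the identity, such that
\[
h\circ\alpha(\gamma)=\alpha_0(\gamma)\circ h
\qquad\text{for all }\gamma\in\Gamma .
\]
\end{theorem}

\begin{theorem}
\label{thm:smooth}
If the action in Theorem~\ref{thm:top} is $C^\infty$ and Anosov, then $h$ is a
$C^\infty$ diffeomorphism.
\end{theorem}

For lattices in groups whose simple factors have rank at least two, the
topological statement was proved by Margulis--Qian \cite{MQ} for Anosov actions
with an invariant measure of full support. Both statements were proved without
an invariant measure by Brown, Rodriguez Hertz and Wang \cite{BRHW}, for
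actions that lift to the universal covering; see also \cite{KL,KLZ}. Those
proofs rely on superrigidity or on higher rank abelian subgroups of semisimple
elements, and neither is available here. In particular the hypothesis that
$\rho$ is defined on $G$ is not automatic. Actions of real hyperbolic lattices
are often flexible, as Fisher showed by bending \cite{Fisher}. For
perturbations of actions of certain Zariski dense groups,
Gorodnik--Hitchman--Spatzier \cite{GHS} proved that a topological conjugacy,
if there is one, is smooth.

For Bianchi groups we obtain finiteness and local rigidity.

\begin{corollary}
\label{cor:bianchi}
Let $\Gamma=\SL(2,\mathcal O)$ and $V=P_k$ with $k$ odd. Consider the
$C^\infty$ Anosov actions on $T$ with linear part $\rho$, required to preserve
a volume if $k=1$. They form finitely many $C^\infty$ conjugacy classes. Those
that are sufficiently $C^1$-close to the linear action are $C^\infty$ conjugate
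to it.
\end{corollary}

Hypothesis (a) cannot be removed from Theorem~\ref{thm:top}.

\begin{theorem}
\label{thm:exotic}
Let $r\geq1$ and let $k\geq r+3$ be odd. A finite index subgroup of
$\SL(2,\mathcal O)$ has volume preserving $C^r$ Anosov actions with linear part
$P_k\oplus P_1$, arbitrarily $C^r$-close to the linear action, that are not
topologically conjugate to any affine action.
\end{theorem}

We do not know whether there are $C^\infty$ examples of this kind, nor whether
hypothesis (b) is necessary.

The obstruction to the existence of $h$ lies in $H^1(\Gamma;C(T,V))$. With
constant coefficients $V$, the first cohomology vanishes in the cocompact case
by Raghunathan \cite{Rag}, and Menal-Ferrer and Porti \cite{MP} showed that in
general it is detected by the ends. We extend this to coefficients in
continuous functions. Neat lattices and the map $\res$ are defined in
Sections~\ref{sec:poly} and~\ref{sec:residue}.

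\begin{theorem}
\label{thm:coh}
Let $\Gamma$ be a neat lattice, with one peripheral subgroup
$\Gamma_1,\dots,\Gamma_m$ for each cusp, $m\geq0$. Let $\Gamma$ act by
homeomorphisms on a compact metric space $X$. Then
\[
\res\colon H^1(\Gamma;C(X,P_k))\longrightarrow
\bigoplus_{i=1}^m C(X)^{\Gamma_i}
\]
is bijective for $k\geq3$. It is injective for all $k\geq1$ if $X$ has an
invariant probability measure of full support.
\end{theorem}

So in the presence of cusps the obstruction group does not vanish. For an
action on $T$, the residues of the obstruction are rotation vectors of the
peripheral subgroups. A separate topological argument shows that they are
constant, and constant residues are exactly those of affine actions.

Section~\ref{sec:poly} fixes notation. Theorem~\ref{thm:coh} is proved in
Section~\ref{sec:coh}, and the constancy of rotation vectors in
Section~\ref{sec:rot}. The remaining results are deduced in
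Section~\ref{sec:rigid}.

\section{Symmetric powers and cusps}
\label{sec:poly}

We realize $P_k$ as the space of polynomials of degree at most $k$ in a
variable $w$, with
\[
(\rho(\gamma^{-1})P)(w)=(cw+d)^kP\Big(\frac{aw+b}{cw+d}\Big),
\qquad \gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix}.
\]
The matrix $n_a=\left(\begin{smallmatrix}1&a\\0&1\end{smallmatrix}\right)$ acts
by $P(w)\mapsto P(w-a)$. The linear form
\[
y\colon P_k\to\C,\qquad y(P)=P^{(k)},
\]
is invariant under $n_a$, and $\ker y=(\rho(n_a)-1)P_k$ for $a\neq0$.

Let $X$ be a compact metric $\Gamma$-space, and $C(X)$ the space of continuous
complex functions, with the supremum norm $\|\cdot\|$ and the action
$\gamma\cdot f=f\circ\gamma^{-1}$. We give $C(X,P_k)=P_k\otimes C(X)$ the
diagonal action, and regard its elements as polynomials with coefficients in
$C(X)$.

We use the upper half space model $\Hy=\{(z,t)\mid z\in\C,\ t>0\}$. Fix an
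$\operatorname{SU}(2)$-invariant hermitian norm on $P_k$. For
$p=\gamma(0,1)$ with $\gamma\in G$, put $|P|_p=|\rho(\gamma)^{-1}P|$. Taking the
supremum over $X$ gives norms on $C(X,P_k)$, with
$|\gamma\cdot P|_{\gamma p}=|P|_p$ for $\gamma\in\Gamma$. An upper triangular
matrix taking $(0,1)$ to $(z,t)$ pulls $P$ back to $t^{-k/2}P(z+tw)$. Hence
\begin{equation}
\label{eq:norm}
|P|_{(z,t)}\asymp t^{-k/2}\sup_{|w-z|\leq t}\|P(w)\|
\asymp\sum_{j=0}^k t^{j-k/2}\|P^{(j)}(z)\|,
\end{equation}
with constants depending only on $k$. Together with the hyperbolic metric,
these norms measure differential forms on $\Hy$ with values in $C(X,P_k)$.

We call a lattice \emph{neat} if no element has a root of unity other than $1$
as an eigenvalue. Every lattice in $G$ has a neat normal subgroup of finite
index. A neat lattice is torsion free and its peripheral subgroups are
unipotent. When working at a given cusp we conjugate in $G$ so as to place it
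at $\infty$. Its stabilizer is then
\[
\Gamma_\infty=\{n_a\mid a\in A\}
\]
for a lattice $A\subset\C$, and $t$ and $y$ refer to these coordinates.

We need the following facts about constant coefficients.

\begin{theorem}[{\cite[Theorem 0.1 and \S3.1]{MP}}]
\label{thm:MP}
Let $\Gamma$ be a neat lattice with $m\geq 0$ cusps, and $k\geq1$. Then
$\dim_\C H^1(\Gamma;P_k)=m$, and restriction is an isomorphism
$H^2(\Gamma;P_k)\to\bigoplus_{i=1}^mH^2(\Gamma_i;P_k)$.
\end{theorem}

\section{Cohomology with coefficients in continuous functions}
\label{sec:coh}

In this section we prove Theorem~\ref{thm:coh}. Let $\Gamma$ be neat, let
$k\geq1$, and let $\sigma\colon\Gamma\to C(X,P_k)$ be a cocycle. It defines an
affine action $P\mapsto\gamma\cdot P+\sigma(\gamma)$, which has a fixed point
exactly when $\sigma$ is a coboundary. A partition of unity on
$\Gamma\backslash\Hy$ provides a smooth map $u\colon\Hy\to C(X,P_k)$ that is
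\emph{equivariant}:
\[
u(\gamma p)=\gamma\cdot u(p)+\sigma(\gamma).
\]
The function $|du|$ is $\Gamma$-invariant. We first control it in the cusps,
and then use this control to find a fixed point.

\subsection{The residue at a cusp}
\label{sec:residue}

\begin{lemma}
\label{lem:cusp}
At each cusp there is a function $g\in C(X)^{\Gamma_\infty}$ such that
\begin{equation}
\label{eq:res}
\|y(\sigma(n_a))-a\,g\|=o(|a|)\qquad\text{as }a\to\infty\text{ in }A.
\end{equation}
If $g=0$, then $u$ can be modified in that cusp so that $|du|=O(t^{1-k/2})$ as
$t\to\infty$.
\end{lemma}

We call $g$ the \emph{residue} of $\sigma$ at the cusp. It is determined by
\eqref{eq:res}, depends linearly on $\sigma$, and vanishes on coboundaries.
This defines the map $\res$ of Theorem~\ref{thm:coh}.

\begin{proof}
Say that a smooth map $f\colon\C\to C(X)$ is periodic if $f(z+a)=n_a\cdot f(z)$
for all $a\in A$. Such a map is bounded, and its derivatives are periodic. Let
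$u_j(z)$ be the $j$-th derivative of the polynomial $u(z,1)$ at $w=z$, so that
$u_{k+1}=0$. Equivariance reads
\begin{equation}
\label{eq:equiv}
u_j(z+a)=n_a\cdot u_j(z)+\sigma(n_a)^{(j)}(z+a).
\end{equation}
Therefore $\bar\partial u_j$ and $\partial u_j-u_{j+1}$ are periodic, where
$\partial=\partial/\partial z$. Put $s=u_0$. By induction
$\partial^js-u_j$ is periodic for $j\leq k+1$. In particular
$f=\bar\partial s$ and $\partial^{k+1}s$ are periodic.

Let $\varphi$ be a smooth radial function on $\C$ with compact support and
integral $1$, and let $\psi=-2\bar z\varphi$. Write
$\varphi_t(z)=t^{-2}\varphi(z/t)$, and similarly $\psi_t$. A direct computation
gives $\partial_t\varphi_t=\bar\partial\psi_t$. Hence the convolution
$s_t=s*\varphi_t$ satisfies, uniformly in $z$,
\begin{equation}
\label{eq:moll}
\bar\partial\partial^js_t=f*\partial^j\varphi_t=O(t^{-j}),\qquad
\partial_t\partial^js_t=f*\partial^j\psi_t=O(t^{-j}).
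\end{equation}
The second estimate with $j=k+1$ shows that $\partial^{k+1}s_t$ has a uniform
limit $g$ as $t\to\infty$, with
\begin{equation}
\label{eq:limit}
\partial^{k+1}s_t=g+O(t^{-k}).
\end{equation}
Since $\partial^{k+1}s$ is periodic, $\partial^{k+1}s_t$ is periodic and its
first derivatives in $z$ and $\bar z$ are $O(1/t)$. So $g$ does not depend on
$z$ and is $\Gamma_\infty$-invariant.

By the mean value property, convolution with $\varphi_t$ fixes holomorphic
polynomials. Thus \eqref{eq:equiv} holds with $\partial^js_t$ in place of
$u_j$. For $j=k$, using \eqref{eq:moll} and \eqref{eq:limit}, we get
\[
y(\sigma(n_a))=\partial^ks_t(a)-n_a\cdot\partial^ks_t(0)
=a\,g+O(|a|t^{-k})+O(\|\partial^ks_t(0)\|).
\]
Letting $a\to\infty$ and then $t\to\infty$ proves \eqref{eq:res}.

It also follows that
\[
u'(z,t)=\sum_{j=0}^k\partial^js_t(z)\,\frac{(w-z)^j}{j!}
\]
is equivariant under $\Gamma_\infty$. Its differential is
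\[
du'=\sum_{j=0}^k\big(\bar\partial\partial^js_t\,d\bar z
+\partial_t\partial^js_t\,dt\big)\frac{(w-z)^j}{j!}
+\partial^{k+1}s_t\,dz\,\frac{(w-z)^k}{k!}.
\]
The forms $dz$, $d\bar z$ and $dt$ have length comparable to $t$. If $g=0$,
then \eqref{eq:norm}, \eqref{eq:moll} and \eqref{eq:limit} give
$|du'|=O(t^{1-k/2})$. On a horoball that projects to an embedded cusp
neighbourhood, replace $u$ by $(1-\chi)u+\chi u'$, where $\chi(t)$ is $0$ near
the boundary and $1$ for large $t$. Extend this modification by equivariance.
\end{proof}

\subsection{Bounded forms}

For $k\geq3$ we find the fixed point as a boundary value of $u$, in the spirit
of Pansu's treatment of $L^p$-cohomology \cite{Pansu}.

\begin{proposition}
\label{prop:bounded}
If $k\geq3$ and $|du|$ is bounded, then $\sigma$ is a coboundary.
\end{proposition}

\begin{proof}
Let $S_t(\xi)=u(\xi,t)(\xi)\in C(X)$, for $\xi\in\C$. Evaluation of a
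polynomial at $\xi$ is holomorphic in $\xi$, so \eqref{eq:norm} gives
\[
\|\partial_tS_t\|+\|\bar\partial S_t\|\leq Ct^{k/2-1}.
\]
Hence $S_t$ converges uniformly as $t\to0$ to a map $S$, with
$\|S-S_t\|\leq Ct^{k/2}$. As $k\geq3$, also $\bar\partial S_t\to0$ uniformly, so
$S$ is holomorphic. Integrating $du$ along the horizontal segment from
$(\xi,t)$ to $(z,t)$ yields
\begin{equation}
\label{eq:close}
\|S(\xi)-u(z,t)(\xi)\|\leq Ct^{k/2}\qquad\text{for }|\xi-z|\leq t.
\end{equation}

If $t\leq R$ and $|\xi|\leq R$, then
$\|P(\xi)\|\leq CR^kt^{-k/2}|P|_{(0,t)}$ for every $P$, by \eqref{eq:norm}.
Integrating $du$ from $(0,1)$ to $(0,R)$, with $R\geq1$, we obtain
\[
\|u(0,R)(\xi)\|\leq CR^k\Big(1+\int_1^Rt^{-k/2-1}\,dt\Big)\leq C'R^k .
\]
With \eqref{eq:close} this shows that $\|S(\xi)\|=O(|\xi|^k)$ at infinity. So
$S$ is a polynomial of degree at most $k$, that is, $S\in C(X,P_k)$.

Now \eqref{eq:close} says that $|u(p)-S|_p$ is bounded on $\Hy$. By
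equivariance, $\gamma\cdot S+\sigma(\gamma)$ has the same property. The
difference $P$ of these two polynomials then satisfies $\|P(z)\|\leq Ct^{k/2}$
for all $z$ and $t$. Thus $P=0$, and $S$ is a fixed point.
\end{proof}

\subsection{Square integrable forms}

For $k\leq2$ we use the $L^2$ vanishing theorem of Raghunathan, with an
additional unitary factor in the coefficients. Bochner formulas with such
coefficients were used by Fisher and Hitchman \cite{FH}.

\begin{proposition}
\label{prop:L2}
Suppose that $X$ has an invariant probability measure $\mu$ of full support,
and that $|du|$ is square integrable on $\Gamma\backslash\Hy$. Then $\sigma$ is
a coboundary.
\end{proposition}

\begin{proof}
For $P_k$-valued forms on $\Hy$, the Matsushima--Murakami formula \cite{MM}
states that
\[
dd^*+d^*d=DD^*+D^*D+H_\rho .
\]
Here $D$ is the exterior differential of the $G$-invariant metric connection,
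and $H_\rho$ is a $G$-invariant operator of order zero. It is positive definite
in degree $1$ by \cite{Rag}; both facts are proved for our representations in
\cite[\S2]{MP}. In degree $0$ it equals $\sum\rho(Y_j)^2$, where the $Y_j$ form
an orthonormal basis of the traceless hermitian matrices, so it is positive
definite there too.

The formula remains valid after tensoring with the identity of $L^2(X,\mu)$, on
which $\Gamma$ acts unitarily. Let $E$ be the flat bundle over
$\Gamma\backslash\Hy$ with fibre $P_k\otimes L^2(X,\mu)$. Integrating, we find
$\varepsilon>0$ with
\begin{equation}
\label{eq:gap}
\|d\eta\|_2^2+\|d^*\eta\|_2^2\geq\varepsilon\|\eta\|_2^2
\end{equation}
for all smooth compactly supported $E$-valued forms $\eta$ of degree $0$ or $1$.

We now argue as Andreotti and Vesentini \cite{AV}. Write $du=\eta+\lim db_i$ in
$L^2$, where the $b_i$ are smooth compactly supported sections of $E$, and
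$\eta$ is orthogonal to the differentials of all such sections. Then $\eta$ is
weakly closed and coclosed. It is smooth, by interior elliptic estimates summed
over an orthonormal basis of $L^2(X,\mu)$. For a compactly supported cutoff
$\chi$, \eqref{eq:gap} gives
$\|\chi\eta\|_2\leq C\|d\chi\|_\infty\|\eta\|_2$. As $\Gamma\backslash\Hy$ is
complete, $\eta=0$. By \eqref{eq:gap} in degree $0$, the $b_i$ converge in
$L^2$ to a section $b$. On $\Hy$ the difference $u-b$ is a constant
$S\in L^2(X,\mu;P_k)$, and
\begin{equation}
\label{eq:fixed}
S=\rho(\gamma)\,S\circ\gamma^{-1}+\sigma(\gamma)\qquad
\text{for all }\gamma\in\Gamma.
\end{equation}

It remains to see that $S$ is continuous; compare \cite{MQ}. Let $W$ be the
space of $\ell\in P_k^*$ such that $\ell\circ S$ agrees almost everywhere with
a continuous function. By \eqref{eq:fixed}, $W$ is $\Gamma$-invariant. Take a
loxodromic $\gamma\in\Gamma$ and $\ell\neq0$ with
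$\ell\circ\rho(\gamma)=\lambda\ell$, $|\lambda|<1$. Iterating
\eqref{eq:fixed} gives
\[
\ell\circ S=\sum_{n\geq0}\lambda^n\,\ell\circ\sigma(\gamma)\circ\gamma^{-n}
\]
in $L^2$, and the series converges uniformly. So $W\neq0$. By the Borel density
theorem $\Gamma$ acts irreducibly on $P_k^*$, hence $W=P_k^*$. Since $\mu$ has
full support, the continuous representative of $S$ satisfies \eqref{eq:fixed}
everywhere.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:coh}}
\label{sec:eis}

If all residues of $\sigma$ vanish, Lemma~\ref{lem:cusp} gives an equivariant
$u$ with $|du|=O(t^{1-k/2})$ in every cusp. Then $|du|$ is bounded for
$k\geq3$. It is square integrable for all $k\geq1$, because the volume element
carries the factor $t^{-3}\,dt$. Injectivity follows from
Propositions~\ref{prop:bounded} and~\ref{prop:L2}.

For surjectivity we use Eisenstein series, as Harder \cite{Harder} does for
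constant coefficients. Let $k\geq3$, fix a cusp, and let
$g\in C(X)^{\Gamma_\infty}$. The form $\eta=g\,(w-z)^k\,dz/k!$ is closed and
$\Gamma_\infty$-invariant, and $|\eta|=O(t^{1+k/2})$. Put
\begin{equation}
\label{eq:eis}
\omega=\sum_{\gamma\in\Gamma/\Gamma_\infty}\gamma_*\eta ,
\end{equation}
where $\gamma$ acts both on $\Hy$ and on the coefficients. For $s>2$ the series
$\sum_\gamma t(\gamma^{-1}p)^s$ converges locally uniformly. It equals
$t^s+O(t^{2-s})$ in the chosen cusp and is $O(t^{2-s})$ in the others
\cite[Ch.~3]{EGM}. Taking $s=1+k/2$, we see that \eqref{eq:eis} converges
locally uniformly, that $|\omega-\eta|=O(t^{1-k/2})$ in the chosen cusp, and
that $|\omega|=O(t^{1-k/2})$ in the others.

A primitive of $\omega$ is equivariant for the cocycle
$\sigma(\gamma)=\int_{p_0}^{\gamma p_0}\omega$, where $p_0$ is a base point. For
fixed $t$, $y(\sigma(n_a))$ differs by a bounded amount from the integral of
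$y(\omega)$ along the horizontal segment from $(0,t)$ to $(a,t)$. By
\eqref{eq:norm} this integral is $a\,g+O(|a|t^{-k})$ in the chosen cusp, and
$O(|a|t^{-k})$ in the others. So $\sigma$ has residue $g$ at the chosen cusp
and $0$ elsewhere. \qed

\medskip
Taking for $X$ a point, and comparing dimensions with Theorem~\ref{thm:MP}, we
obtain:

\begin{corollary}
\label{cor:const}
For every $k\geq1$, the map $\res\colon H^1(\Gamma;P_k)\to\C^m$ is bijective.
\end{corollary}

\section{Rotation vectors of the peripheral subgroups}
\label{sec:rot}

In this section $V=P_k$, and a lattice $A\subset\C$ acts on $T=V/\Lambda$ by
homeomorphisms, the element $a$ having linear part $\rho(n_a)$. Functions on
$T$ are identified with periodic functions on $V$.

\begin{proposition}
\label{prop:rot}
Let $g\colon T\to\C$ be continuous and $A$-invariant. Suppose that for every
$a\in A$ and every lift $F\colon V\to V$ of its action there is $b\in\C$ with
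\begin{equation}
\label{eq:drift}
y(F^nv)-y(v)=n\,(b-a\,g(v))+o(|n|)\qquad\text{as }n\to\pm\infty,
\end{equation}
uniformly in $v$. Then $g$ is constant.
\end{proposition}

The proof needs three lemmas. Their purpose is to read the rotation vector of a
level set of $g$ from a finitely generated module, which forces a rational
relation.

Assume that $g$ is not constant, and fix one of its values $c$. For $\delta>0$
put
\[
O=\{v\in V\mid g(v)\neq c\},\qquad O_\delta=\{v\in V\mid |g(v)-c|>\delta\}.
\]
Let $H_q=H_q(V,O;\C)$, and let $M_{q,\delta}\subset H_q$ be the image of
$H_q(V,O_\delta;\C)$. These are modules over $R=\C[\Lambda]$, and the
$M_{q,\delta}$ increase to $H_q$ as $\delta\to0$. Every lift $F$ acts on them,
semilinearly with respect to the automorphism $\rho(n_a)$ of $R$.

Given $\delta$, a sufficiently fine $\Lambda$-periodic triangulation of $V$ has
a periodic subcomplex $Y_\delta$ with
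\[
O_\delta\subset Y_\delta\subset O .
\]
Then $M_{q,\delta}$ lies in the image of $H_q(V,Y_\delta;\C)$. As $R$ is
noetherian, $M_{q,\delta}$ is finitely generated.

\begin{lemma}
\label{lem:inf}
Some $M_{q,\delta}$ has infinite dimension over $\C$.
\end{lemma}

\begin{proof}
Otherwise every $H_q$ is a union of finite dimensional submodules, hence a
direct sum of generalized eigenspaces of $\Lambda$. Only the trivial character
contributes to the homology of $\Lambda$. So $H_*(\Lambda;H_q)=0$ unless the
space of invariants $H_q^\Lambda$ is nonzero.

Let $N=\dim_\R V$ and $K=g^{-1}(c)\subset T$, and consider the spectral
sequence of the covering,
\[
E^2_{p,q}=H_p(\Lambda;H_q)\ \Longrightarrow\ H_{p+q}(T,T\setminus K;\C).
\]
Since $K\neq\emptyset$, the limit is nonzero in degree $N$. As $H_q=0$ for
$q>N$, there is a largest $q$ with $H_q^\Lambda\neq0$. Moreover $q\geq1$,
because $O\neq\emptyset$. The term $E^2_{N,q}\cong H_q^\Lambda$ lies in the last
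nonzero row and column, so it survives. This is impossible, since
$H_j(T,T\setminus K;\C)=0$ for $j>N$.
\end{proof}

Fix such a module $M=M_{q,\delta_0}$ and finitely many generators $m_i$. For a
surjective homomorphism $\nu\colon\Lambda\to\Z$, let $R_\nu\subset R$ be the
span of the $\lambda$ with $\nu(\lambda)\geq0$. If $\nu(\tau)=1$ and
$R_0=\C[\ker\nu]$, then $R_\nu=R_0[\tau]$ is noetherian. We filter $M$ by
\[
M_j=\tau^j\sum_iR_\nu m_i,\qquad j\in\Z .
\]
The choice of $\nu$ uses the logarithmic limit set of Bergman \cite{Bergman},
in the form given by Bieri and Strebel \cite{BS}.

\begin{lemma}
\label{lem:nu}
One can choose $\nu$ invariant under all $\rho(n_a)$, $a\in A$, and such that
$M_0\neq M_1$.
\end{lemma}

\begin{proof}
Let $I\subset R$ be the annihilator of $M$. Let $\Sigma$ be the set of nonzero
$\nu\in\operatorname{Hom}(\Lambda,\R)$ such that $I$ contains no element $1-r$
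in which $r$ is a linear combination of elements $\lambda$ with
$\nu(\lambda)>0$. This is a closed cone in
$\operatorname{Hom}(\Lambda,\R)\setminus\{0\}$. It is $A$-invariant, because
$I$ is.

Since $M$ is finitely generated and infinite dimensional, the zero set of $I$
contains an irreducible curve. Some $\lambda\in\Lambda$ is nonconstant on this
curve, so it vanishes at a point of its smooth projective model. The order of
vanishing at that point is an integral element $\nu$ of $\Sigma$.

Let $L$ be the unipotent automorphism of $\operatorname{Hom}(\Lambda,\Z)$
induced by an element of $A$, and let $j$ be maximal with $(L-1)^j\nu\neq0$.
Then $(L-1)^j\nu=\lim_{n\to\infty}j!\,n^{-j}L^n\nu$ is an integral element of
$\Sigma$ fixed by $L$. Apply this successively to two generators of $A$, which
commute, and rescale. We obtain an $A$-invariant surjection
$\nu\colon\Lambda\to\Z$ in $\Sigma$.

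If $M_0=M_1=\tau M_0$, then by Nakayama's lemma some element of $1+\tau R_\nu$
annihilates $M_0$, hence $M$. This contradicts $\nu\in\Sigma$.
\end{proof}

The real linear extension of $\nu$ to $V$ vanishes on
$(\rho(n_a)-1)V=\ker y$. Therefore $\nu=\operatorname{Re}(\kappa y)$ for some
$\kappa\in\C^*$.

\begin{lemma}
\label{lem:rational}
For $a$, $F$ and $b$ as in \eqref{eq:drift}, the number
$\theta=\operatorname{Re}(\kappa(b-ac))$ is rational.
\end{lemma}

\begin{proof}
Let $\varepsilon>0$. We first show that there is a constant $C$ such that, for
all $n,j\in\Z$,
\begin{equation}
\label{eq:shift}
F^nM_0\subset M_j\qquad\text{whenever }j\leq n\theta-\varepsilon|n|-C.
\end{equation}
Choose $\delta\leq\delta_0$ with $2\delta|\kappa a|<\varepsilon$. By excision,
each $m_i$ is represented by a relative cycle of $(V,O_\delta)$ supported in
$\{|g-c|<2\delta\}$. Its image under $F^n$ is again a relative cycle of
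$(V,O_\delta)$, and by \eqref{eq:drift} it is supported in
$\{\nu\geq n\theta-\varepsilon|n|-C_1\}$. In $(V,Y_\delta)$ this image is
homologous to a simplicial relative cycle made of faces of simplices that meet
its support.

Let $Z_j\subset H_q$ be the image of the simplicial relative cycles of
$(V,Y_\delta)$ supported in $\{\nu\geq j\}$. We have just seen that
$F^nm_i\in Z_j\cap M$ for $j\leq n\theta-\varepsilon|n|-C_2$. The simplicial
chains supported in $\{\nu\geq0\}$ form a finitely generated $R_\nu$-module. So
$Z_0\cap M$ is finitely generated over $R_\nu$, and lies in some $M_{-C_3}$.
Multiplying by $\tau^j$ gives $Z_j\cap M\subset M_{j-C_3}$. Finally, $F^nM_0$
is generated over $R_\nu$ by the $F^nm_i$, because $\nu$ is invariant. This
proves \eqref{eq:shift}.

Invariance of $\nu$ also gives $F^nM_j=\tau^jF^nM_0$. Applying
\eqref{eq:shift} to $n$ and $-n$, and letting $\varepsilon\to0$, we find
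integers $j_n$ and $j_n'$ with
\begin{equation}
\label{eq:squeeze}
M_{j_n'}\subset F^nM_0\subset M_{j_n},\qquad
\lim_{n\to\infty}\frac{j_n}n=\lim_{n\to\infty}\frac{j_n'}n=\theta .
\end{equation}

The quotient $M_0/M_1$ is a nonzero finitely generated $R_0$-module. Let $d$ be
its Krull dimension. For a finitely generated $R_0$-module $Q$ of dimension at
most $d$, put
\[
e(Q)=\sum_{\dim R_0/\mathfrak p=d}\operatorname{length}Q_{\mathfrak p}.
\]
This nonnegative integer is additive in exact sequences and invariant under
semilinear isomorphisms, and $e_0=e(M_0/M_1)>0$. For $R_\nu$-submodules
$B,B'\subset M$, each lying between two terms of the filtration, define
\[
[B:B']=e(B/(B\cap B'))-e(B'/(B\cap B')).
\]
Then $[B:B'']=[B:B']+[B':B'']$ and $[FB:FB']=[B:B']$. Also $[B:B']\geq0$ if
$B'\subset B$, and $[M_0:M_j]=je_0$. By \eqref{eq:squeeze},
\[
j_ne_0\leq[M_0:F^nM_0]=n\,[M_0:FM_0]\leq j_n'e_0 .
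\]
Hence $\theta=[M_0:FM_0]/e_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rot}]
Fix a basis $a_1,a_2$ of $A$, with lifts $F_1,F_2$ and constants $b_1,b_2$ as in
\eqref{eq:drift}. Suppose that $g$ is not constant. By the lemmas, for every
value $c$ of $g$ there is $\kappa\neq0$ such that
$\operatorname{Re}(\kappa y)$ is integral on $\Lambda$ and
\[
\operatorname{Re}(\kappa(b_i-a_ic))\in\mathbf Q,\qquad i=1,2.
\]
There are only countably many such $\kappa$. As $a_1$ and $a_2$ are linearly
independent over $\R$, the value $c$ is determined by $\kappa$ and these two
rational numbers. So $g(T)$ is countable. Being connected, it is a point, a
contradiction.
\end{proof}

\section{Global rigidity}
\label{sec:rigid}

\subsection{The semiconjugacy}

Let $\alpha$ be as in Theorem~\ref{thm:top}. Let $\widetilde\Gamma$ be the
group of pairs $(\gamma,F)$, where $F\colon V\to V$ is a lift of
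$\alpha(\gamma)$. It is an extension of $\Gamma$ by $\Lambda$, which we do not
assume to split.

\begin{lemma}
\label{lem:lift}
If $\Gamma$ is neat, there is an affine action $\beta$ of $\widetilde\Gamma$ on
$V$, with linear part $\rho$, in which each $\lambda\in\Lambda$ acts as the
translation by $\lambda$.
\end{lemma}

\begin{proof}
We must show that the class of the extension vanishes in $H^2(\Gamma;V)$. By
Theorem~\ref{thm:MP} it suffices to check this on each peripheral subgroup. So
we may assume that there are cusps, and then $V=P_k$. The group
$H^2(\Gamma_\infty;V)$ is the space of coinvariants $V/\ker y$. Up to sign, the
class is represented by the commutator $\lambda\in\Lambda$ of lifts of two
generators of $\Gamma_\infty$.

For every lift $F$ of an element of $\alpha(\Gamma_\infty)$, the function
$y\circ F-y$ is periodic. Since $\Gamma_\infty$ is abelian, it preserves a
probability measure on $T$. Integrating $y\circ F-y$ against this measure
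defines a homomorphism from the group of these lifts to $\C$, equal to $y$ on
$\Lambda$. It kills commutators, so $y(\lambda)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:top}]
Assume first that $\Gamma$ is neat, and take $\beta$ from
Lemma~\ref{lem:lift}. Regard $X=T$ as a $\Gamma$-space through $\alpha$. For
$\tilde\gamma=(\gamma,F)$, the map
\[
\sigma(\gamma)=\beta(\tilde\gamma)\circ F^{-1}-\id
\]
is periodic and depends only on $\gamma$. For $S\in C(T,V)$ we have
\[
\beta(\tilde\gamma)\circ(\id+S)\circ F^{-1}=\id+\gamma\cdot S+\sigma(\gamma).
\]
Hence $\sigma$ is a cocycle. If it is a coboundary and $S$ is a fixed point,
then $\tilde h=\id+S$ satisfies
$\tilde h\circ F=\beta(\tilde\gamma)\circ\tilde h$, and it descends to the
required map $h$. When $\Gamma$ is cocompact, $\sigma$ is a coboundary by
Theorem~\ref{thm:coh}, applied to each summand of $V$.

Suppose that there are cusps, so that $V=P_k$, and let $g$ be the residue of
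$\sigma$ at one of them. Let $\tilde\gamma=(n_a,F)$ and
$b=y(\beta(\tilde\gamma)0)$. Then $y\circ\beta(\tilde\gamma)=y+b$, so
\[
y(\sigma(n_a^{-n}))=y\circ F^n-y-nb .
\]
Thus \eqref{eq:res} becomes \eqref{eq:drift}, and $g$ is constant by
Proposition~\ref{prop:rot}. By Corollary~\ref{cor:const} there is a cocycle
$\zeta\colon\Gamma\to V$ with the same residues as $\sigma$ at all cusps. The
maps $\beta(\tilde\gamma)-\zeta(\gamma)$ form another action as in
Lemma~\ref{lem:lift}, whose associated cocycle is $\sigma-\zeta$. This is a
coboundary by Theorem~\ref{thm:coh}, which finishes the neat case.

In general, let $\Gamma'\subset\Gamma$ be a neat normal subgroup of finite
index, and let $\tilde h$ be the map just obtained for $\Gamma'$. Given
$(\gamma,F)\in\widetilde\Gamma$, the map
$\rho(\gamma)\circ\tilde h\circ F^{-1}$ also semiconjugates the lifts of
$\alpha(\Gamma')$ to affine maps with linear part $\rho$. Its difference $S$
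with $\tilde h$ is periodic, and the bounded set
\[
\{S(v)-S(v')\mid v,v'\in V\}
\]
is $\rho(\Gamma')$-invariant. The vectors with bounded $\Gamma'$-orbit form a
subspace, which is $G$-invariant by the Borel density theorem. This subspace is
zero, because a loxodromic element has an eigenvalue of modulus greater than
$1$ on every $P_k$ with $k\geq1$. So $S$ is constant, and
$h\circ\alpha(\gamma)=\alpha_0(\gamma)\circ h$ for an affine map
$\alpha_0(\gamma)$ with linear part $\rho(\gamma)$. Since $h$ has degree one it
is surjective, and therefore $\alpha_0$ is an action.
\end{proof}

\begin{rem}
If $\Gamma$ is neat and has cusps, Corollary~\ref{cor:const} provides affine
actions in which a peripheral element has an irrational rotation vector. These
actions have no finite orbit. So, in contrast with \cite{BRHW}, the action
$\alpha_0$ need not become linear on a subgroup of finite index.
\end{rem}

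\subsection{Smoothness}

We use wave front sets, which were applied to conjugacies of Anosov actions by
Fisher, Kalinin and Spatzier \cite{FKS}. The stable foliation of a $C^\infty$
Anosov diffeomorphism has uniformly smooth leaves, and in foliation boxes the
conditional densities of the volume are uniformly smooth along the leaves
\cite{LMM}. Integration by parts along the leaves then gives the following
special case of \cite[Theorem 8.3.1]{FKS}.

\begin{lemma}
\label{lem:WF}
If a continuous function is constant on the local stable leaves of a $C^\infty$
Anosov diffeomorphism, then every covector in its wave front set annihilates
the stable bundle. The same holds for the unstable leaves and bundle.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Let $f=\alpha(\gamma_0)$ be Anosov. By Franks and Manning
\cite{Franks,Manning}, $\rho(\gamma_0)$ is hyperbolic, and $f$ is conjugate to
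it by a homeomorphism homotopic to the identity. Since $\rho(\gamma_0)$ has no
nonzero bounded orbit, the argument at the end of the previous proof shows that
this homeomorphism differs from $h$ by a translation. So $h$ is a
homeomorphism.

Let $V=E^s\oplus E^u$ be the hyperbolic splitting of $\rho(\gamma_0)$. Fix a
nonzero covector $\xi$ at a point of $V$. Let $W$ be the vector space of real
linear forms $\ell$ on $V$ such that $\xi$ is not in the wave front set of
$\ell\circ\tilde h$. We claim that $W$ contains all linear forms. If not, there
is a vector $v\neq0$ annihilated by $W$.

For each $\gamma\in\Gamma$, the diffeomorphism
$\alpha(\gamma\gamma_0\gamma^{-1})$ is Anosov. The map $\tilde h$ sends its
lifted stable leaves into translates of $\rho(\gamma)E^s$, and its lifted
unstable leaves into translates of $\rho(\gamma)E^u$. The covector $\xi$ cannot
annihilate both of its invariant bundles. So by Lemma~\ref{lem:WF}, $W$
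contains the annihilator of $\rho(\gamma)E^s$ or that of $\rho(\gamma)E^u$.
This shows that
\[
\rho(\Gamma)v\subset E^s\cup E^u .
\]
By the Borel density theorem the same holds for $\rho(G)v$. This orbit is
connected and avoids $0$, so it lies in one of the two subspaces. Its span is
then a nonzero representation of $G$ on which $|\det\rho(\gamma_0)|\neq1$. This
is absurd, because $G$ is perfect, and the claim follows. Since $\xi$ was
arbitrary, $h$ is $C^\infty$.

It remains to see that $J=|\det Dh|$ does not vanish. Its integral is the
volume of $T$, and $(J\circ f)\,|\det Df|=J$. Thus the transitive Anosov
diffeomorphism $f$ preserves an absolutely continuous measure. By the
Liv\v{s}ic--Sinai theorem \cite[Theorem 4.14]{Bowen}, it preserves a measure
with positive continuous density $J_0$. The function $J/J_0$ is continuous and
$f$-invariant, hence a positive constant. So $h$ is a diffeomorphism.
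\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bianchi}]
By Theorems~\ref{thm:top} and~\ref{thm:smooth}, such an action is smoothly
conjugate to an affine action $x\mapsto\rho(\gamma)x+b(\gamma)$. The central
element $-1\in\Gamma$ acts on $V$ as $-1$, so after conjugating by a translation
we have $b(-1)=0$. Commutation with $-1$ then gives $2b(\gamma)=0$ for all
$\gamma$. As $\Gamma$ is finitely generated, there are finitely many
possibilities for $b$.

If $\alpha$ is $C^1$-close to the linear action, structural stability of
$\rho(\gamma_0)$ shows that $h$ can be taken $C^0$-close to the identity. The
translation above can then be taken small. So $b$ is small on a finite
generating set, and $2b=0$ forces $b=0$.
\end{proof}

\subsection{Reducible linear parts}

\begin{proof}[Proof of Theorem~\ref{thm:exotic}]
Let $\Gamma\subset\SL(2,\mathcal O)$ be neat of finite index, acting linearly
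on $X=\C^2/\mathcal O^2$. Let $\phi$ be a smooth nonconstant function on
$\C/\mathcal O$. The function $g(x_1,x_2)=\phi(x_2)$ is
$\Gamma_\infty$-invariant. Let $\sigma$ be the cocycle with residue $g$ at
$\infty$ constructed in Subsection~\ref{sec:eis}.

A coset $\gamma\Gamma_\infty$ is determined by the bottom row
$(c,d)\in\mathcal O^2$ of $\gamma^{-1}$. We have
$\gamma\cdot g=\phi(cx_1+dx_2)$, and
$t(\gamma^{-1}p)\asymp(|c|^2+|d|^2)^{-1}$ for $p$ in a compact set. So the
corresponding term of \eqref{eq:eis} has $C^r$ norm on $X$ at most
\[
C\,(|c|^2+|d|^2)^{r/2-1-k/2}.
\]
This is summable over $\mathcal O^2\setminus\{0\}$ for $k\geq r+3$. Hence
$\sigma$ takes values in $C^r(X,P_k)$.

Let $\Lambda_k\subset P_k$ consist of the polynomials with coefficients in
$\mathcal O$. For $\varepsilon>0$, the formula
\[
\alpha_\varepsilon(\gamma)(v,x)=
\big(\rho(\gamma)v+\varepsilon\,\sigma(\gamma)(\gamma x),\ \gamma x\big)
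\]
defines a volume preserving $C^r$ action on $(P_k/\Lambda_k)\times X$. It tends
to the linear action as $\varepsilon\to0$. Since $k$ is odd, loxodromic elements
are hyperbolic on $P_k\oplus P_1$, so $\alpha_\varepsilon$ is Anosov for small
$\varepsilon$.

By \eqref{eq:res}, along the orbit of $(v,x)$ under the natural lift of
$\alpha_\varepsilon(n_a)$, $a\neq0$, the coordinate $y(v)$ grows at the rate
$\varepsilon a\,g(x)$. This rate depends on $x$. For an affine map with the same
linear part the rate is constant, and a map at bounded distance from the
identity does not change it. So no map homotopic to the identity semiconjugates
$\alpha_\varepsilon$ to an affine action. Any topological conjugacy to an affine
action would give such a map, after composition with an automorphism of the
torus.
\end{proof}

\end{document}
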